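\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ev}{\operatorname{ev}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\begin{document}

\title[Curvature growth and the Oka principle]{Curvature growth and the Oka principle on affine-algebraic submanifolds in $\C^N$}
\author{Claude}
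\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\C^N$ be an affine-algebraic submanifold of dimension $n$. We prove that every topological vector bundle of rank at least $n$ over $M$ has a holomorphic structure and a Hermitian metric whose curvature grows polynomially. In rank greater than $n$ these data are unique up to an isomorphism of finite order. This is the Oka principle with growth conditions of Griffiths and Cornalba-Griffiths, in the stable range. As an application, every rational cohomology class of even degree is represented by an analytic cycle of polynomial volume growth. The proofs use Toeplitz operators on weighted Bergman spaces.

\bigskip
\noindent{\sc Mathematics Subject Classification} (2020): 32L05, 32Q56, 32C25, 32A36.

\smallskip
\noindent{\sc Keywords}: Oka principle, finite order, curvature, analytic cycle, Bergman space.
\end{abstract}
\maketitle

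\section{Introduction}

An algebraic submanifold of $\C^N$ can be viewed in two ways. As a Stein manifold it obeys the Oka principle: by Grauert \cite{Grauert}, each topological vector bundle has exactly one holomorphic structure up to isomorphism, and so each rational cohomology class of even degree is carried by an analytic cycle. As an algebraic variety it does not, since Hodge theory often prevents these bundles and cycles from being algebraic. The difference is measured by growth at infinity.

Throughout, $M\subset \C^N$ is a connected affine-algebraic submanifold of dimension $n\ge1$, with the metric $g$ induced from $\C^N$. We put $\rho=(1+|z|^2)^{1/2}$ and $M_R=M\cap\{\rho\le R\}$.

Stoll \cite{Stoll} showed that a closed analytic set of pure dimension $k$ is algebraic exactly when its volume in $\{\rho\le R\}$ is $O(R^{2k})$. Cornalba-Griffiths \cite{CG} gave a curvature criterion for a bundle to be algebraic. With these results in view, Chen-Xiong \cite{CX} asked how function theory and geometry are related on submanifolds of $\C^N$, and they showed how the rate of decay of curvature governs the dimension of Bergman spaces. In such theorems the growth is a hypothesis. Our concern is the growth that can always be achieved.

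\begin{definition}
A Hermitian holomorphic vector bundle $(E,h)$ over $M$ has finite order if its curvature satisfies $|\Theta_h|_{g,h}=O(\rho^\lambda)$ for some $\lambda$. A holomorphic section or morphism $s$ has finite order if $\log^+|s|=O(\rho^\lambda)$ for some $\lambda$. An isomorphism has finite order if this holds for it and for its inverse.
\end{definition}

The following question goes back to Griffiths \cite{Griffiths} and is a central theme of \cite{CG}.

\begin{problem}[Oka principle with growth conditions]\label{prob:main}
Does every topological vector bundle over $M$ come from a bundle of finite order, and from only one up to isomorphisms of finite order? Is every class in $H^{2k}(M,\mathbb Q)$ represented by an analytic cycle whose volume grows polynomially?
\end{problem}

Line bundles and divisors are treated in \cite{Griffiths,CG}. There the exponential sequence reduces the problem to a linear $\db$-equation. To our knowledge, no general result was available in higher rank or codimension. We shall prove the following.

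\begin{theorem}\label{th:exist}
Every topological complex vector bundle of rank $r\ge n$ over $M$ is isomorphic to a Hermitian holomorphic vector bundle of finite order.
\end{theorem}

\begin{theorem}\label{th:unique}
If two bundles of finite order and of rank $r>n$ over $M$ are topologically isomorphic, then there is a holomorphic isomorphism of finite order between them.
\end{theorem}

Together with Grauert's theorem these give

\begin{corollary}
Every holomorphic vector bundle of rank at least $n$ over $M$ has a Hermitian metric with polynomially bounded curvature. For $r>n$ the forgetful map
$$
{\rm Vect}^r_{\rm f.o.}(M)\longrightarrow {\rm Vect}^r_{\rm top}(M)
$$
on isomorphism classes is bijective. In particular, the Grothendieck group of bundles of finite order is the topological $K$-group $K^0(M)$.
\end{corollary}

Classifying maps can be controlled as well.

\begin{theorem}\label{th:grass}
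Let $G$ be the Grassmannian of subspaces of codimension $r$ in $\C^m$, where $r\ge n$ and $m-r\ge n$. Every continuous map $M\to G$ is homotopic to a holomorphic map $f$ with $|df|=O(\rho^\lambda)$ for some $\lambda$.
\end{theorem}

For cycles the restriction on the rank plays no role, and the second question of Problem \ref{prob:main} is answered in full.

\begin{theorem}\label{th:cycle}
Let $k\ge1$. Every nonzero class in $H^{2k}(M,\mathbb Q)$ is a positive rational multiple of the class of a closed analytic subset $Z\subset M$ of pure codimension $k$ with
$$
{\rm vol}(Z\cap M_R)=O(R^\lambda)\quad\text{for some }\lambda .
$$
\end{theorem}

\begin{remark}
(1) Taking determinants in Theorem \ref{th:exist} gives back the case of line bundles. If $n\le3$, every topological bundle is the sum of a line bundle and a trivial one, so existence holds in all ranks.

(2) Theorem \ref{th:unique} has content even for $M=\C^n$. It says that a bundle of rank $r>n$ with polynomially bounded curvature has a holomorphic trivialization of finite order.
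\end{remark}

Polynomial growth is the correct scale. The following application of Stokes' formula, in the spirit of \cite{CG}, shows that the exponent cannot be bounded in terms of $n$ and $N$.

\begin{example}
Let $M=\{F=0\}\subset\C^3$ have degree $m\ge4$, with closure smooth and transverse to the plane at infinity. The form $\omega_0={\rm Res}(dz_1\wedge dz_2\wedge dz_3/F)$ is holomorphic on $\overline M$, and $|\omega_0|_g=O(\rho^{1-m})$. Choose an integral class on $\overline M$ that vanishes on the curve at infinity and pairs nontrivially with $\omega_0$. Represent it by a form $\alpha$ with compact support in $M$. Suppose $c_1(E)=[\alpha]$ and $|\Theta_h|=O(\rho^\lambda)$ with $\lambda>-2$. The end of $M$ is asymptotically conical, so $c_1(E,h)=\alpha+d\beta$ with $|\beta|=O(\rho^{\lambda+1})$. Since $c_1(E,h)\wedge\omega_0=0$, integration over $M_R$ gives $0\ne\int\alpha\wedge\omega_0=O(R^{\lambda+5-m})$. Hence $\lambda\ge m-5$.
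\end{example}

The proofs rest on the fact that the Hodge-theoretic obstructions disappear in infinite dimensions. We show that each class in $K^0(M)$ is the index of a family $T(z)$ of Fredholm operators that depends \emph{polynomially} on $z\in M$ and has a polynomial inverse modulo a Schatten class. After a generic constant perturbation, $T(z)$ is surjective with polynomial bounds, and its kernel is the required bundle. For uniqueness we attach such a family to each bundle of finite order, and we show by a Weierstrass-type product that perturbations of Schatten class do not affect its index.

Several ingredients are borrowed. Koszul complexes of Bergman spaces are familiar from \cite{EP}, and the zigzag proving their exactness is H\"ormander's \cite{Hormander}. Our parametrix uses weights of the kind found in Berndtsson's division formula \cite{Berndtsson}. The index computation belongs to the circle of ideas of \cite{BdM,GH}. Small singular values are estimated row by row, as in random matrix theory \cite{RV}. The existence of polynomial families was suggested by the theorem of Thomason and Friedlander-Walker on $K$-theory with the Bott element inverted (see \cite{FW}), but we do not use that theorem.

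Our method depends on general position and leaves the following part of Problem \ref{prob:main} open.

\begin{problem}
Does Theorem \ref{th:exist} hold for $2\le r<n$, and Theorem \ref{th:unique} for $2\le r\le n$?
\end{problem}

\section{Preliminaries}

\subsection{Geometry at infinity}
The letters $C,c$ denote positive constants that may change from line to line. A function on $M$ is \emph{moderate} if it is $O(\rho^C)$. We use the {\L}ojasiewicz inequality in the following form (cf. \cite{BCR}, \S\,2.6). If $\tau\ge1$ is a proper continuous semialgebraic function on a semialgebraic set, then every locally bounded semialgebraic function on that set is $O(\tau^C)$.

Thus the curvature of $g$ is moderate, and near each $z$ the manifold $M$ is a graph of slope at most $1$ over a ball of radius $c\rho(z)^{-C}$ in $T_zM$. Since ${\rm vol}(M_R)=O(R^{2n})$, for $R\ge2$ and $0<\varepsilon<1$,
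\begin{equation}\label{eq:net}
M_R\ \text{has an $\varepsilon$-net of at most } R^C\varepsilon^{-2n}\text{ points}
\end{equation}
for the geodesic distance. We also recall the mean value inequality $u(z)\le C\int_{M\cap\mathbb B(z,1)}u$ for psh functions $u\ge0$, and that $M$ has the homotopy type of a finite complex of dimension at most $n$ \cite{AF}.

The function $\rho|_M$ has finitely many critical values. A proper Nash submersion onto an interval is Nash trivial \cite{CS}. So for large $R_0$ there is a Nash diffeomorphism from $M\setminus M_{R_0}$ onto $\Sigma\times(R_0,\infty)$, with $\Sigma$ compact, whose second component is $\rho$. The compact set $M_*=M_{R_0+1}$ is a deformation retract of $M$. Contracting the second factor gives a smooth homotopy $\kappa_s:M\to M$, $0\le s\le1$, semialgebraic outside a compact set, such that
\begin{equation}\label{eq:kappa}
\kappa_0={\rm id},\qquad \kappa_1(M)\subset M_*,\qquad
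\rho\circ\kappa_s+|\partial_s\kappa_s|+|d\kappa_s|\le C\rho^C .
\end{equation}

\subsection{Two consequences of H\"ormander's estimate}
We allow the fibres of a bundle to be separable Hilbert spaces, and we measure morphisms and curvature in operator norm. The only bundles of infinite rank that occur are trivial bundles, denoted by their fibres, and subbundles of these. H\"ormander's estimate for Nakano positive bundles (\cite{Demailly}, VIII.6) applies to them, since its proof makes no use of the rank.

Let $\cR$ be the ring of holomorphic functions of finite order on $M$, and let $\Gamma(V)$ be the $\cR$-module of sections of finite order of $V$. For an operator $A$ put
$$
\sigma(A)=\inf_{|y|=1}|A^*y| .
$$
Thus $\sigma(A)\ge1/\Lambda$ means that each $y$ has a preimage of norm at most $\Lambda|y|$. A holomorphic morphism $A$ is \emph{moderate} if $|A|$ and $|\nabla A|$ are moderate. It is a \emph{moderate surjection} if $1/\sigma(A)$ is moderate too.

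\begin{lemma}\label{lm:lift}
Let $V$ have finite order and let $A:V\to W$ be a moderate surjection. Then $\ker A$ has finite order, its second fundamental form is moderate, and $\Gamma(V)\to\Gamma(W)$ is onto.
\end{lemma}

\begin{proof}
Put $A^\dagger=A^*(AA^*)^{-1}$. The second fundamental form of $\ker A$ is $-A^\dagger\nabla A$, and the Gauss equation bounds the curvature.

Let $y\in\Gamma(W)$, and let $x_0$ be a smooth section with $Ax_0=y$. Then $\db x_0$ is a closed form with values in $\ker A$. We have $i\partial\db\rho^l\ge\rho^{l-2}i\partial\db|z|^2$ for $l\ge2$. So for $\Phi=b\rho^l$ with $b,l$ large, H\"ormander's estimate gives a holomorphic $x$ with
\begin{equation}\label{eq:hor}
Ax=y,\qquad \int_M|x-x_0|^2e^{-\Phi}\le\int_M|\db x_0|^2e^{-\Phi},
\end{equation}
provided the right side is finite. It is finite for $x_0=A^\dagger y$. Since $|x|^2e^{\Phi}$ is psh, the mean value inequality shows that $x$ has finite order.
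\end{proof}

If $V,W$ are trivial and $|A|$, $|\nabla A|$, $1/\sigma(A)$ are at most $(j\rho)^C$ for some $j\ge2$, the same proof gives \eqref{eq:hor} for $\Phi=(j\rho)^l$, with $l$ independent of $j$.

\begin{lemma}\label{lm:frame}
Suppose a Hermitian holomorphic bundle of rank $r$ on the unit ball of $\C^N$ has $|\Theta|\le\varepsilon_0$, where $\varepsilon_0=\varepsilon_0(N,r)$ is small. Then on the ball of radius $1/2$ it has a holomorphic frame $(s_i)$ with Gram matrix between $1/2$ and $2$, and with $|\nabla s_i|\le C(N,r)$.
\end{lemma}

\begin{proof}
In a radially parallel orthonormal frame $(e_i)$ the connection matrix is $O(\varepsilon_0)$. The Bochner-Martinelli formula then gives the interior estimate
$$
\sup_{\mathbb B'}|u|\le C\big(\|u\|_{L^2(\mathbb B'')}+\sup_{\mathbb B''}|\db u|\big),\qquad \mathbb B'\Subset\mathbb B''.
$$
Solve $\db u_i=\db e_i$ with $\|u_i\|_{L^2}=O(\varepsilon_0)$ and put $s_i=e_i-u_i$. The interior estimate bounds the Gram matrix. Integration by parts bounds $\nabla s_i$ locally in $L^2$, and the interior estimate applies again because $\db\nabla s_i=\Theta s_i$.
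\end{proof}

\subsection{A general position theorem}
Let $\cS$ be the ideal of compact operators whose singular values are $O(j^{-c})$ for some $c>0$. A \emph{polynomial family} is the restriction to $M$ of a polynomial on $\C^N$ whose coefficients are bounded operators between two Hilbert spaces. It is \emph{negligible} if the coefficients can be taken in $\cS$. We write $T\equiv T'$ if $T-T'$ is negligible. We call $T$ \emph{elliptic} if $ST\equiv1$ and $TS\equiv1$ for some polynomial family $S$.

Given an orthonormal basis $(e_j)$, let $Q_j$ be the projection onto the closed span of $e_{j+1},e_{j+2},\dots$, and put $\Omega e_j=j^{-2}e_j$. In a space $H\oplus\C^k$ we list the basis of $\C^k$ first. When finitely many negligible families $K$ are given, we choose the bases by applying the Gram-Schmidt process to the singular vectors of all their coefficients and to an arbitrary basis, taken in turn. Then
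\begin{equation}\label{eq:adapted}
\|K(z)Q_j\|+\|Q_jK(z)\|\le C\rho(z)^Cj^{-c},\qquad z\in\C^N .
\end{equation}
Taking for $j$ a suitable moderate function of $z$, we get
\begin{equation}\label{eq:K}
|Kx|\le\tfrac12|x|+C\rho^C|\Omega x|,\qquad |K^*y|\le\tfrac12|y|+C\rho^C|\Omega y| .
\end{equation}

\begin{proposition}\label{prop:gp}
Let $H,H'$ be Hilbert spaces with bases, and let $A:V\to W$, $I:V\to H$, $L:H'\to W$ be moderate morphisms. Suppose that $A$ is fibrewise Fredholm of index $r\ge n$, and that
\begin{equation}\label{eq:apriori}
|x|\le C\rho^C(|Ax|+|\Omega Ix|),\qquad |y|\le C\rho^C(|A^*y|+|\Omega L^*y|)
\end{equation}
for all $x\in V$, $y\in W$. Then there is a constant operator $X:H\to H'$ in $\cS$, of arbitrarily small norm, such that $A+LXI$ is a moderate surjection.

If $A_j,I_j,L_j$ $(j\ge1)$ satisfy these hypotheses with the same $r,H,H'$ and with all bounds of the form $C(j\rho)^C$, then one $X$ gives $1/\sigma(A_j+L_jXI_j)\le C(j\rho)^C$ for all $j$.
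\end{proposition}

\begin{proof}
We prove the second statement and drop the index $j$. Let $G$ be a matrix of independent standard complex Gaussians. Put $X=\Omega G\Omega$ and $A'=A+LXI$. The matrix $\Omega^{1/2}G\Omega^{1/2}$ is a centered Gaussian vector in the space of Hilbert-Schmidt operators. So for any $0<b\le1$, the event $\mathcal A$ that its norm is at most $b$ has positive probability. On $\mathcal A$ we have $X\in\cS$, $\|X\|\le b$ and $|Xv|^2\le|v|\,|\Omega v|$, and likewise for $X^*$. Hence on $\mathcal A$ the morphism $A'$ satisfies \eqref{eq:apriori}, with new nonrandom constants.

Fix $R\ge2$, $j\le R$ and $z\in M_R$. Let $\Lambda=R^C$ bound these constants at $z$, and also the Hilbert-Schmidt norm of $L\Omega$. Choose an orthonormal basis $(f_i)$ of $W_z$ such that the vectors $\Omega L^*f_i$ are orthogonal. Their lengths $\gamma_i$ satisfy $\sum\gamma_i^2\le\Lambda^2$. The rows $a_i(x)=\langle A'x,f_i\rangle$ are independent, and $a_i(x)$ is Gaussian with variance $\gamma_i^2|\Omega Ix|^2$. Deleting a row raises the index by one. We may therefore choose a subspace $Y_i\subset V_z$ of dimension $r+1$ on which all rows except $a_i$ vanish, as a measurable function of those rows.

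Let $\varepsilon\le\Lambda^{-3}/8$. Suppose that $\mathcal A$ occurs and that $|A'^*y|<\varepsilon$ for a unit vector $y=\sum y_if_i$. By \eqref{eq:apriori}, $\sum\gamma_i^2|y_i|^2\ge(2\Lambda)^{-2}$. So there is an index $i$ with
$$
\gamma_i\ge(4\Lambda)^{-1},\qquad |y_i|\ge(4\Lambda^2)^{-1}.
$$
At most $16\Lambda^4$ indices satisfy the first inequality. For $x\in Y_i$ we have $|a_i(x)||y_i|=|\langle A'x,y\rangle|\le\varepsilon|x|$. Together with \eqref{eq:apriori} this gives
$$
|A'x|=|a_i(x)|\le4\Lambda^2\varepsilon|x|,\qquad |\Omega Ix|\ge|x|/(2\Lambda)\qquad (x\in Y_i).
$$
The second condition involves only the other rows. Condition on these rows. When the second condition holds, $a_i|_{Y_i}$ is a Gaussian vector in $\C^{r+1}$ with covariance at least $(8\Lambda^2)^{-2}$, so the first has probability at most $(32\Lambda^4\varepsilon)^{2r+2}$. Thus
$$
{\rm Prob}\big(\mathcal A\text{ and }\sigma(A'(z))<\varepsilon\big)\le R^C\varepsilon^{2r+2}.
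$$

On $\mathcal A$ the function $\sigma(A')$ is $R^C$-Lipschitz along curves in $M_{R+1}$. By \eqref{eq:net} and $r\ge n$, the probability that $\mathcal A$ occurs and $\sigma(A')<\varepsilon/2$ somewhere on $M_R$, for some $j\le R$, is at most $R^C\varepsilon^2$. Take $\varepsilon=R^{-C'}$ with $C'$ large, let $R$ run over the integers, and apply the Borel-Cantelli lemma.
\end{proof}

By \eqref{eq:K}, an elliptic family satisfies \eqref{eq:apriori} with $I=L=1$. Hence

\begin{corollary}\label{cor:gp}
If $T$ is elliptic of numerical index at least $n$, then $T+X$ is a moderate surjection for some $X\in\cS$.
\end{corollary}

\section{Bergman spaces on a neighborhood of $M$}

Since $M$ is affine, $TM$ has an algebraic complement $\mathcal N$ in $M\times\C^N$. The map $(z,v)\mapsto z+v$ sends a semialgebraic neighborhood of the zero section of $\mathcal N$ biholomorphically onto an open set $U'\supset M$. This gives a holomorphic semialgebraic retraction $\pi:U'\to M$. Let $M$ be the zero set of polynomials $F_i$. After multiplying them by a constant, we find an integer $\nu\ge0$ such that $\psi:=\rho^{2\nu}\sum|F_i|^2\ge1$ outside $U'$. Put
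$$
U=\{\psi<1\},\qquad \tau=\frac{\rho^2}{1-\psi}=\sum_{j\ge0}\rho^2\psi^j .
$$
We write $w$ for points of $U$ and $z$ for points of $M$. The function $\tau$ is a semialgebraic exhaustion of $U$ with $i\partial\db\tau\ge i\partial\db|w|^2$, and $\tau=\rho^2$ on $M$.

Let $(E,h)$ be a bundle of finite order and finite rank on $M$. Give
$$
\cE_q=\pi^*E\otimes{\textstyle\bigwedge^q}\C^N\quad\text{the metric}\quad \rho^{2q}e^{-\varphi}\pi^*h,\qquad \varphi=t\tau^k .
$$
For $k$ and $t$ large, the curvature of $\cE=\bigoplus\cE_q$ is at least $\frac12t\tau^{k-1}i\partial\db|w|^2$ in the sense of Nakano. Let $\cH=\bigoplus\cH_q$ be the Bergman space of $\cE$ for Lebesgue measure on $U$, let $\cH^+$ and $\cH^-$ be its even and odd parts, and let $\Pi$ be the Bergman projection.

A \emph{symbol} is a bounded smooth morphism $a$ between two such bundles, formed with the same $\varphi$, such that $|\db a|=O(\tau^C)$. This notion does not depend on $\varphi$. Each argument below involves finitely many symbols, or a family with uniform bounds. We take first $k$ and then $t$ large enough for them.

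\begin{lemma}\label{lm:hankel}
We have $\tau^{-1/2}\Pi\in\cS$. If $a$ is a symbol, then $(1-\Pi)a\Pi\in\cS$, and its norm is $O(t^{-1/2})$ as $t\to\infty$. In particular, $\Pi b\Pi a\Pi\equiv\Pi ba\Pi$ for symbols $a,b$.
\end{lemma}

\begin{proof}
Let $(s_i)$ be an orthonormal basis of $\cH$. Lemma \ref{lm:frame} on the ball $\mathbb B(w,c\tau(w)^{-C})$, with the mean value inequality, gives $\sum|s_i(w)|^2\le C\tau(w)^C$. So ${\bf 1}_{\{\tau\le R\}}\Pi$ has Hilbert-Schmidt norm at most $R^C$ for $R\ge2$. The $j$-th singular value of $\tau^{-1/2}\Pi$ is then at most $R^{-1/2}+R^Cj^{-1/2}$, and we take $R$ to be a small power of $j$.

For $s\in\cH$, the section $(1-\Pi)as$ is the minimal solution of $\db u=(\db a)s$. Hence, for $k$ large,
$$
\|(1-\Pi)as\|^2\le\frac Ct\int_U\tau^{1-k}|\db a|^2|s|^2\le\frac Ct\|\tau^{-1/2}s\|^2,
$$
where these last constants do not depend on $t$.
\end{proof}

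Let $\iota:\cE_q\to\cE_{q-1}$ be contraction with $w-z$. It is a polynomial in $z$ whose coefficients are holomorphic symbols. It defines a polynomial family $\delta(z):\cH\to\cH$ of degree $-1$ with $\delta^2=0$, the Koszul differential.

To construct a parametrix, write $F_i(w)-F_i(z)=\sum_jF_{ij}(w,z)(w_j-z_j)$ with polynomials $F_{ij}$, and put
$$
\gamma=\frac{1+\bar w\cdot z}{\rho(w)^2},\qquad
\xi_j=\frac{\bar w_j}{\rho(w)^2}\sum_{l=0}^{\mu-1}\gamma^l+\gamma^\mu\rho(w)^{2\nu}\sum_i\overline{F_i(w)}F_{ij}(w,z).
$$
As polynomials in $z$, the $\xi_j$ have coefficients $O(1/\rho(w))$ if $\mu\ge2$ is large. So exterior multiplication by $\xi=(\xi_j)$ is a polynomial in $z$ whose coefficients are symbols. Since $1-\gamma=\bar w\cdot(w-z)/\rho(w)^2$, we have for $z\in M$
\begin{equation}\label{eq:square}
(\iota+\xi\wedge)^2=\sum_j(w_j-z_j)\xi_j=1-(1-\psi(w))\gamma^\mu .
\end{equation}
The coefficients of $(1-\psi)\gamma^\mu$ are $O(1/\tau)$. Put $\eta=\Pi(\xi\wedge)\Pi$ and $D=\delta+\eta$. By Lemma \ref{lm:hankel},
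\begin{equation}\label{eq:param}
\delta\eta+\eta\delta=1+K,\qquad K\equiv0,\qquad D^2\equiv1 .
\end{equation}

Next let $\ev:\cH_0\to E$ be the morphism over $M$ given at $z$ by $s\mapsto s(z)$. Here $E$ carries the metric $he^{-\varphi}$, which has the same sections of finite order as $h$. By Lemma \ref{lm:frame} and Cauchy's estimates, $\ev$ is moderate. Put $\cZ_0=\ker\ev$, and $\cZ_q=\ker\delta\cap\cH_q$ for $q\ge1$.

\begin{lemma}\label{lm:exact}
Each $\cZ_q$ is a subbundle of finite order with moderate second fundamental form. The morphisms $\ev:\cH_0\to E$ and $\delta:\cH_{q+1}\to\cZ_q$ are moderate surjections.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:lift} and induction on $q$, it suffices to prove surjectivity at each $z\in M$ with a bound $C\rho(z)^C$. We write $\lesssim$ for inequalities up to such a factor. Choose $\varepsilon=c\rho(z)^{-C}$ so that Lemma \ref{lm:frame} provides a frame of $\cE_0$ on $\mathbb B(z,4\varepsilon)\subset U$. Let $\chi$ be a cut-off function supported in $\mathbb B(z,2\varepsilon)$ and equal to $1$ on $\mathbb B(z,\varepsilon)$. Let $\theta$ be exterior multiplication by $\overline{(w-z)}/|w-z|^2$. Then $\iota\theta+\theta\iota=1$, and $|\theta|+|\db\theta|\lesssim1$ on $U\setminus\mathbb B(z,\varepsilon)$. We let $\iota,\theta$ act on the values of forms, so that $\iota$ commutes with $\db$.

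We claim that if $\alpha$ is a smooth $\cE_q$-valued $L^2$ form of type $(0,p)$, $p\ge1$, which vanishes on $\mathbb B(z,\varepsilon)$ and satisfies $\db\alpha=0$, $\iota\alpha=0$, then
$$
\alpha=\db\iota\beta\quad\text{with $\beta$ smooth and }\|\beta\|\lesssim\|\alpha\| .
$$
This is trivial for $p>N$, and we descend on $p$. The form $\db(\theta\alpha)=\db\theta\wedge\alpha$ satisfies the hypotheses with $p+1,q+1$, so it equals $\db\iota\beta'$. Let $\beta$ be the minimal solution of $\db\beta=\theta\alpha-\iota\beta'$. Applying $\iota$ proves the claim.

Let $s\in\cZ_q$ at $z$. In the chosen frame put $\mathfrak d=\sum_j{\bf e}_j\wedge\partial/\partial w_j$, where $({\bf e}_j)$ is the standard basis of $\C^N$, and
$$
x_0(w)=\int_0^1u^q(\mathfrak ds)(z+u(w-z))\,du .
$$
Since $\iota\mathfrak d+\mathfrak d\iota=q+\sum(w_j-z_j)\partial/\partial w_j$ on $\cE_q$, we have $\iota x_0=s$. Moreover $|x_0|\lesssim\|s\|$ on $\mathbb B(z,2\varepsilon)$. The section $x_1=\chi x_0+(1-\chi)\theta s$ satisfies $\iota x_1=s$, and the claim gives $\db x_1=\db\iota\beta$. Then $x=x_1-\iota\beta$ lies in $\cH_{q+1}$, with $\delta x=s$ and $\|x\|\lesssim\|s\|$.

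Finally, extend $v\in E_z$ with constant coefficients in the frame, and write $\db(\chi v)=\db\iota\beta$. The section $\chi v-\iota\beta\in\cH_0$ has value $v$ at $z$ and norm $\lesssim|v|$.
\end{proof}

The following consequence is close to the results of \cite{CG} on sections of finite order.

\begin{proposition}\label{prop:gen}
Let $E$ have finite order and rank $r$, and let $m\ge r+n$. Then $E$ is the pull-back of the universal quotient bundle by a holomorphic map $f$, with $|df|$ moderate, into the Grassmannian of subspaces of codimension $r$ in $\C^m$. Moreover $E$ is a direct summand of $\C^m$ by morphisms of finite order, so $\Gamma(E)$ is a finitely generated projective $\cR$-module.
\end{proposition}

\begin{proof}
On $\cH_0$ we have $\ev\circ(1+K)=\ev\circ\,\delta\eta=0$. So $x=\ev^*y$ satisfies $x=-K^*x$. By \eqref{eq:K} and Lemma \ref{lm:exact}, $|y|\le C\rho^C|\Omega\ev^*y|$. Proposition \ref{prop:gp} with $A=0:\C^m\to E$, $I=1$ and $L=\ev$ gives a moderate surjection $S:\C^m\to E$. Put $f(z)=\ker S(z)$; then $df$ is the second fundamental form of $\ker S$. Lemma \ref{lm:lift}, applied to ${\rm Hom}(E,\C^m)\to{\rm Hom}(E,E)$, gives a right inverse of $S$ of finite order.
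\end{proof}

\section{Proofs of Theorem \ref{th:exist}, Theorem \ref{th:grass} and Theorem \ref{th:cycle}}

A norm continuous Fredholm family on the compact set $M_*$ has an index $\ind\in K^0(M_*)$. It is additive and invariant under homotopy (cf. \cite{Atiyah}, Appendix).

\begin{proposition}\label{prop:index}
For every topological vector bundle $\mathcal V$ over $M$ there is an elliptic polynomial family $T$ with $\ind T=[\mathcal V|_{M_*}]$.
\end{proposition}

\begin{proof}
Write $\mathcal V$ as the image of a smooth family $e_0$ of orthogonal projections of $\C^m$. Put $e=e_0\circ\kappa_1\circ\pi$ on $U$. By \eqref{eq:kappa}, $e$ is a symbol and ${\rm im}\,e|_M\cong\mathcal V$. We apply \S\,3 to the trivial bundle $E=\C^m$.

By Lemma \ref{lm:hankel}, the commutator of $\Pi$ with a self-adjoint symbol lies in $\cS$ and has norm $O(t^{-1/2})$. In particular this holds for $[\Pi,e]$, and hence for $\Pi e\Pi-(\Pi e\Pi)^2$. Let $P$ be the spectral projection of $\Pi e\Pi$ for $[\frac12,1]$. It preserves the degree, and
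\begin{equation}\label{eq:P}
P-e\Pi\in\cS,\qquad \|P-e\Pi\|=O(t^{-1/2}).
\end{equation}
Since $e$ commutes with $\iota+\xi\wedge$, we have $PD\equiv DP$. By \eqref{eq:param}, the family
$$
T=PD:P\cH^+\to P\cH^-
$$
is elliptic. It remains to compute its index. From now on $z\in M_*$.

The pointwise adjoint $\iota^*$ is exterior multiplication by $\overline{(w-z)}/\rho(w)^2$. For $0\le s\le1$ put $b_s=\iota+(1-s)\xi\wedge{}+s\iota^*$. By \eqref{eq:square}, $b_s^2$ is the scalar
$$
(1-s)\big(1+O(1/\tau)\big)+s\,|w-z|^2/\rho(w)^2 .
$$
Its real part is bounded below by a positive constant outside a compact subset of $U$. Toeplitz operators with compactly supported symbols are compact, so $Pb_sP$ is Fredholm on $P\cH$. Thus, with $b=b_1$,
$$
\ind T=\ind(Pb:P\cH^+\to P\cH^-).
$$

We now compare $e(w)$ with $e(z)$. Choose $\varepsilon>0$ so that, for all $z\in M_*$, the closed ball of radius $2\varepsilon$ about $z$ lies in $U$ and $\|e(w)-e(z)\|\le1/2$ on it. Let $\chi$ be a cut-off function supported in $\mathbb B(0,2\varepsilon)$ and equal to $1$ on $\mathbb B(0,\varepsilon)$. On $\cE\oplus\cE$ put
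$$
v=\chi(w-z)e(z)e(w),\qquad
a=\begin{pmatrix}b&v^*\\ v&-b\end{pmatrix},\qquad \tilde e=e(w)\oplus e(z).
$$
The symbol $a$ is self-adjoint and commutes with $\tilde e$. Since $b$ commutes with $v$ and $v^*$,
$$
a^2=(b^2+v^*v)\oplus(b^2+vv^*)\ge c>0\quad\text{on ${\rm im}\,\tilde e$}
$$
at every point of $U$, with $c$ independent of $z$ and $t$. By \eqref{eq:P}, the projection $\tilde P=P\oplus e(z)\Pi$ is within $O(t^{-1/2})$ of $\tilde e\Pi$. Hence $\|[a,\tilde P]\|=O(t^{-1/2})$, and
$$
(\tilde Pa\tilde P)^2\ge\big(c-O(t^{-1/2})\big)\tilde P .
$$
Fix $t$ so large that $\tilde Pa\tilde P$ is invertible on ${\rm im}\,\tilde P$ for all $z\in M_*$. This operator is odd if we reverse the parity of the second summand, and its off-diagonal entries are compact. Therefore
$$
\ind T=\ind\big(\Pi b:e(z)\cH^+\to e(z)\cH^-\big).
$$
On $\cH$ we have $\Pi b=\delta+\delta^*$. By Lemma \ref{lm:exact}, the kernel of this self-adjoint operator is the orthogonal complement of $\cZ_0$ in $\cH_0$, which $\ev$ maps isomorphically onto $\C^m$. So the last index is $[{\rm im}\,e|_{M_*}]$.
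\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}]
Let $\mathcal V$ have rank $r\ge n$, and take $T$ as in Proposition \ref{prop:index}. By Corollary \ref{cor:gp}, some $T+X$ with $X\in\cS$ is a moderate surjection. By Lemma \ref{lm:lift}, $E=\ker(T+X)$ is a Hermitian holomorphic bundle of finite order. Its class in $K^0(M)=K^0(M_*)$ is $\ind T=[\mathcal V]$. On a complex of dimension $n\le2r$, stably isomorphic complex bundles of rank $r$ are isomorphic. Thus $E\cong\mathcal V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:grass}]
Let $\mathcal Q$ be the universal quotient bundle on $G$, and let $f_0:M\to G$ be continuous. Theorem \ref{th:exist} and Proposition \ref{prop:gen} give a holomorphic $f:M\to G$ with $|df|$ moderate and $f^*\mathcal Q\cong f_0^*\mathcal Q$. The map $G\to BU(r)$ is $(2(m-r)+1)$-connected, so $f$ is homotopic to $f_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cycle}]
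Let $0\neq\alpha\in H^{2k}(M,\mathbb Q)$. The Chern character is a rational isomorphism. So there is a bundle of rank $r\ge n$ with Chern character $r+(-1)^{k-1}l\alpha$ for some integer $l\ge1$. Its $k$-th Chern class is $(k-1)!\,l\alpha$. By Theorem \ref{th:grass} we may write this bundle as $f^*\mathcal Q$, with $f$ holomorphic and $|df|$ moderate.

Let $Y\subset G$ be the Schubert variety representing $c_k(\mathcal Q)$. By Sard's theorem, for almost every $u\in U(m)$ the map $f$ is transverse to all Schubert cells of $uY$. Then $Z_u=f^{-1}(uY)$ has pure codimension $k$ and class $(k-1)!\,l\alpha$. The average $\vartheta=\int[uY]\,du$ is an invariant current, and hence a smooth form. If $\omega$ is the K\"ahler form of $g$, Fubini's theorem gives
$$
\int_{U(m)}{\rm vol}(Z_u\cap M_R)\,du=\int_{M_R}f^*\vartheta\wedge\frac{\omega^{n-k}}{(n-k)!}\le C\int_{M_R}|df|^{2k}\le CR^{\lambda-1}
$$
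for some $\lambda$. So $\sum_j2^{-j\lambda}{\rm vol}(Z_u\cap M_{2^j})<\infty$ for almost every $u$, and we take $Z=Z_u$.
\end{proof}

\section{Proof of Theorem \ref{th:unique}}

We need an index with values in $K_0(\cR)$. Call an $\cR$-linear map $T$ \emph{perfect} if, as a complex in degrees $0,1$, it is quasi-isomorphic to a bounded complex of finitely generated projective modules. Let $\Ind T\in K_0(\cR)$ be its Euler characteristic. The following is standard (cf. \cite{Weibel}, Chapter II, \S\,9). If two of the three maps in a morphism of short exact sequences are perfect, or if two of $T$, $T'$, $T'T$ are perfect, then so is the third, and $\Ind$ is additive. For a morphism of bundles these notions refer to the induced map on $\Gamma$.

Call a polynomial family $T:H\to H'$ \emph{full} if there is a polynomial family $B:\C^k\to H'$ such that $(T,B):H\oplus\C^k\to H'$ is a moderate surjection. A product of full families is full. By Lemma \ref{lm:lift} and Proposition \ref{prop:gen}, a full elliptic family is perfect, and
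$$
\Ind T=[\Gamma(\ker(T,B))]-[\cR^k].
$$

\begin{proposition}\label{prop:zero}
If $K\equiv0$ and $1+K:H\to H$ is full, then $\Ind(1+K)=0$.
\end{proposition}

\begin{proof}
Adding an identity summand and zero columns, we may assume that $\dim H=\infty$ and $k\ge n$. Let $J$ and $p$ be the projections of $H\oplus\C^k$ onto $H$ and $\C^k$. Write $T_0=(1+K,B)=J+\hat K$, so that $\hat K\equiv0$. We replace the rows of $T_0$ one at a time by constant rows:
$$
T_j=A_j+(1-Q_j)X,\qquad A_j=J+Q_j\hat K .
$$
The $A_j$ satisfy \eqref{eq:apriori} with $I=1$, $L=1-Q_j$ and bounds $C(j\rho)^C$. Indeed, the first inequality follows from \eqref{eq:K}. For the second, the identity $A_j^*y=T_0^*Q_jy+J^*(1-Q_j)y$ gives
$$
|Q_jy|\le C\rho^C\big(|A_j^*y|+|(1-Q_j)y|\big),
$$
and $|(1-Q_j)y|\le j^2|\Omega(1-Q_j)y|$. So Proposition \ref{prop:gp} gives $X$ with $\|X\|\le1/10$ and $1/\sigma(T_j)\le C(j\rho)^C$. Put $E_j=\ker T_j$. We shall trivialize $E_0\oplus\C$ by an infinite product of isomorphisms $E_{j-1}\oplus\C\to E_j\oplus\C$.

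{\it Step 1.} The families $T_{j-1}$ and $T_j$ differ only in their $j$-th rows, which we call $a$ and $b$. By \eqref{eq:hor} there are holomorphic $s,s'$ with $T_{j-1}s=e_j=T_js'$ and
\begin{equation}\label{eq:size}
\log^+|s|+\log^+|s'|\le C(j\rho)^C .
\end{equation}
Define $\phi_j:E_{j-1}\oplus\C\to E_j\oplus\C$ by
$$
\phi_j(v,\zeta)=\big(v'-b(v')s',\,b(v')\big),\qquad v'=v+\zeta s .
$$
Its inverse is obtained by exchanging $(a,s)$ and $(b,s')$. So $\log|\phi_j^{\pm1}|\le C(j\rho)^C$.

{\it Step 2.} Put $R_j=j^c$ with $c$ small, and let $j$ be large. By \eqref{eq:adapted}, $\|Q_{j-1}\hat K\|\le1/10$ on the ball $\mathbb B_j=\mathbb B(0,R_j^2)\subset\C^N$. On this ball the operators $(T_i,p):H\oplus\C^k\to H\oplus\C^k$, for $i=j-1,j$, are within $1/5$ of the identity. In particular $p$ identifies $E_{j-1}$ and $E_j$ with $\C^k$ over $M\cap\mathbb B_j$, with uniform bounds. On $\mathbb B_j$ put
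$$
s_0=(T_{j-1},p)^{-1}(e_j,0),\qquad s_0'=(T_j,p)^{-1}(e_j,0).
$$
We claim that $s,s'$ can be chosen to satisfy \eqref{eq:size} and also
\begin{equation}\label{eq:close}
|s-s_0|+|s'-s_0'|=O(j^{-2})\quad\text{on }M_{R_j}.
\end{equation}
Let $\chi$ be a cut-off function supported in $M_{4R_j}$ and equal to $1$ on $M_{3R_j}$. Apply \eqref{eq:hor} to $x_0=\chi s_0+(1-\chi)T_{j-1}^\dagger e_j$ with $\Phi=(j\rho)^l$. The resulting $s$ satisfies \eqref{eq:size}, and
$$
\int_{M_{2R_j}}|s-s_0|^2\le e^{(2jR_j)^l}\int_{M\setminus M_{3R_j}}(j\rho)^Ce^{-(j\rho)^l}\le Ce^{-j}.
$$
The same applies to $s'$, and the mean value inequality gives \eqref{eq:close}.

{\it Step 3.} Put $\alpha=b(s_0)$, and $\beta(y)=b\big((T_{j-1},p)^{-1}(0,y)\big)$ for $y\in\C^k$. These are holomorphic and uniformly bounded on $\mathbb B_j$, and $|\alpha-1|=|(b-a)(s_0)|\le1/4$. In the coordinates $y=p(v)$, \eqref{eq:close} gives
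$$
\phi_j(y,\zeta)=\big(y,\,\beta(y)+\alpha\zeta\big)+O(j^{-2})\,|(y,\zeta)|\quad\text{on }M_{R_j}.
$$
Fix an integer $m$ such that $R_j^{m}\ge j^2$ for all $j$. Let $f_j$ and $g_j$ be the Taylor polynomials at $0$, of degree $m$, of $\log\alpha$ and $\beta$. By Cauchy's estimates they approximate these functions within $O(j^{-2})$ on $\mathbb B(0,R_j)$, and $|f_j|+|g_j|\le C\rho^m$ on $\C^N$. Compose $\phi_j$ on the left with the automorphism
$$
(v,\zeta)\mapsto\big(v,\,e^{-f_j}(\zeta-g_j(p(v)))\big)
$$
of $E_j\oplus\C$. The new $\phi_j$ still satisfies $\log|\phi_j^{\pm1}|\le C(j\rho)^C$ on $M$, and it equals $1+O(j^{-2})$ on $M_{R_j}$ in the coordinates above.

It follows that $(p\oplus1)\phi_j\cdots\phi_1$ converges locally uniformly to a holomorphic isomorphism $\phi:E_0\oplus\C\to\C^{k+1}$. At a point $z$, the factors with $j$ large and $R_j\ge\rho(z)$ contribute a bounded amount to $\log|\phi^{\pm1}|$. There are at most $C\rho(z)^C$ other factors, and each contributes at most $C\rho(z)^C$. So $\phi$ has finite order, and $[\Gamma(E_0)]=[\cR^k]$.
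\end{proof}

\begin{corollary}\label{cor:inv}
If $T\equiv T'$ are full and elliptic, then $\Ind T=\Ind T'$.
\end{corollary}

\begin{proof}
Let $S$ be a parametrix. Adjoin enough zero columns to $S$ and apply Corollary \ref{cor:gp}. This shows that $S$ becomes full after a negligible change. Then $TS$ and $T'S$ are full and $\equiv1$, so $\Ind T=-\Ind S=\Ind T'$.
\end{proof}

\begin{proposition}\label{prop:class}
Let $E$ and $D$ be as in \S\,3. After a negligible change of $\eta$, the family $D:\cH^+\to\cH^-$ is full and $\Ind D=[\Gamma(E)]$.
\end{proposition}

\begin{proof}
The family $1+K=\delta\eta+\eta\delta$ commutes with $\delta$, and it restricts to $\delta\eta$ on $\cZ_q$. We apply Proposition \ref{prop:gp} to
$$
A:\cZ_q\oplus\C^n\to\cZ_q,\qquad A(x,\zeta)=(1+K)x,
$$
with $I$ the inclusion in $\cH_q\oplus\C^n$ and $L=\delta:\cH_{q+1}\to\cZ_q$. The index of $A$ is $n$, and the first inequality of \eqref{eq:apriori} follows from \eqref{eq:K}. For the second, take adjoints in $A(Lx,0)=L(1+K)x$. By \eqref{eq:K} this gives $|L^*y|\le C\rho^C(|A^*y|+|\Omega L^*y|)$, while $|y|\le C\rho^C|L^*y|$ by Lemma \ref{lm:exact}.

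We obtain $X=(X_q,B_q)$ with $X_q:\cH_q\to\cH_{q+1}$ in $\cS$. Replace $\eta$ by $\eta+\sum X_q$. Then \eqref{eq:param} still holds, with a new $K$, and
\begin{equation}\label{eq:onto}
\cZ_q\oplus\C^n\to\cZ_q,\qquad (x,\zeta)\mapsto\delta(\eta x+B_q\zeta)
\end{equation}
is a moderate surjection for every $q\ge0$. Applying this to $\delta y$, we see that each $y\in\cH_{q+1}$ can be written, with moderate bounds, as
\begin{equation}\label{eq:decomp}
y=\eta x+B_q\zeta+y',\qquad x\in\cZ_q,\quad y'\in\cZ_{q+1}.
\end{equation}

This has two consequences. First, write $y'=\delta x'$. Then $y=D(x+x')+B_q\zeta-\eta x'$, where $\eta x'$ has degree $q+3$. By descending induction on the degree, $D$ is full. Second, write $x=\delta x''$. Then $y-(1+K)x''-B_q\zeta\in\cZ_{q+1}$, and \eqref{eq:onto} for $q+1$ shows that $1+K$ is full on $\cH_{q+1}$. By Proposition \ref{prop:zero}, its index there is $0$.

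By Lemmas \ref{lm:lift} and \ref{lm:exact} the sequences
$$
0\to\Gamma(\cZ_{q+1})\to\Gamma(\cH_{q+1})\xrightarrow{\ \delta\ }\Gamma(\cZ_q)\to0,\qquad
0\to\Gamma(\cZ_0)\to\Gamma(\cH_0)\to\Gamma(E)\to0
$$
are exact, and $\cZ_N=0$. By descending induction, $1+K$ is perfect of index $0$ on every $\Gamma(\cZ_q)$.

Put $\mathcal F_q=\Gamma(\cH_q\oplus\cH_{q+2}\oplus\cdots)$ and $\mathcal G_q=\Gamma(\cZ_q)\oplus\mathcal F_{q+2}$. The map $D$ sends each term of the first filtration below into the corresponding term of the second:
$$
\mathcal F_0\supset\mathcal G_0\supset\mathcal F_2\supset\mathcal G_2\supset\cdots,\qquad
\mathcal F_1=\mathcal F_1\supset\mathcal G_1\supset\mathcal F_3\supset\cdots .
$$
By the exact sequences, the maps induced on the successive quotients are $\Gamma(E)\to0$, the maps $1+K$ on $\Gamma(\cZ_q)$ for $q$ even, and the identity maps of $\Gamma(\cZ_q)$ for $q$ odd. Hence $\Ind D=[\Gamma(E)]$.
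\end{proof}

The last ingredient is an analogue for $\cR$ of the cancellation theorem of Bass \cite{Bass}.

\begin{lemma}\label{lm:cancel}
Let $\mathcal P$ be a finitely generated projective $\cR$-module of rank $r>n$. If $\mathcal P\oplus\cR\cong\mathcal P'\oplus\cR$, then $\mathcal P\cong\mathcal P'$.
\end{lemma}

\begin{proof}
Write $\mathcal P=p\cR^m$ with $p^2=p$. It suffices to move a given unimodular element $(s,a)\in\mathcal P\oplus\cR$ to $(0,1)$ by an automorphism. Let $\Lambda=\exp(CR^C)$ bound $s,a,p$, their first derivatives, and $1/(|s|+|a|)$ on $M_{R+1}$. Choose $v$ uniformly in the unit ball of $\C^m$, and put $s'=s+apv$.

Suppose that $z\in M_R$ and $|s'(z)|<\varepsilon\le1/(2\Lambda)$. Then $|a(z)|\ge1/(4\Lambda^2)$. As a map onto its image, $p(z)$ has $\sigma\ge1$. So this event has probability at most $C(\Lambda^2\varepsilon)^{2r}$. By \eqref{eq:net}, the probability that $|s'|<\varepsilon/2$ somewhere on $M_R$ is at most $\Lambda^C\varepsilon^{2r-2n}$. Take for $\varepsilon$ a large power of $1/\Lambda$. The Borel-Cantelli lemma gives $v$ with $|s'|\ge\exp(-C\rho^C)$ on $M$.

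Now let $\Phi=b\rho^l$ with $b,l$ large, so that $i\partial\db\Phi+{\rm Ric}_g\ge0$ and $\int_M|s'|^{-2n-4}e^{-\Phi}<\infty$. Under these conditions Skoda's division theorem (\cite{Skoda}; see \cite{Demailly}, VIII.9) gives holomorphic $\ell_1,\dots,\ell_m$ with
$$
\sum\ell_is'_i=1,\qquad \int_M|\ell|^2|s'|^{-2n-2}e^{-\Phi}<\infty .
$$
By the mean value inequality $\ell_i\in\cR$. So $s'$ is unimodular, and three transvections give $(s,a)\mapsto(s',a)\mapsto(s',1)\mapsto(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
Let $E$ and $E'$ be the two bundles, and let $u_0:E\to E'$ be a smooth unitary isomorphism. Let $\mathcal T:E\to\kappa_1^*E$ and $\mathcal T':E'\to\kappa_1^*E'$ be parallel transport along the paths $s\mapsto\kappa_s(z)$. The variation formula for parallel transport gives
$$
|\nabla\mathcal T|\le C\int_0^1\big(|\Theta_E|\circ\kappa_s\big)\,|\partial_s\kappa_s|\,|d\kappa_s|\,ds .
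$$
This is moderate by \eqref{eq:kappa}, and the same holds for $\mathcal T'$. Since $M_*$ is compact, the unitary isomorphism $\mathcal T'^{-1}(\kappa_1^*u_0)\mathcal T$ has moderate covariant derivative. Its pull-back $u$ to $U$ is therefore a symbol, and so is $u^{-1}$.

Form $\cH,\Pi,D$ for $E$ and $\cH',\Pi',D'$ for $E'$, with the same weight $\varphi$, and modify $D,D'$ as in Proposition \ref{prop:class}. Put $W=\Pi'u:\cH\to\cH'$. Since $u$ commutes with $\iota+\xi\wedge$, Lemma \ref{lm:hankel} gives
$$
W^*W\equiv1,\qquad WW^*\equiv1,\qquad WD\equiv D'W .
$$
The restrictions of $W$ to $\cH^\pm$ are constant Fredholm operators. So they are full, and their indices are multiples of $[\cR]$. Corollary \ref{cor:inv}, applied to $WD$ and $D'W$ on $\cH^+$, now shows that $[\Gamma(E)]-[\Gamma(E')]$ is a multiple of $[\cR]$. As the ranks agree, it is zero.

Thus $\Gamma(E)$ and $\Gamma(E')$ are stably isomorphic, and by Lemma \ref{lm:cancel} they are isomorphic. By Proposition \ref{prop:gen}, an isomorphism between these modules and its inverse are given by matrices over $\cR$. They define the required isomorphism $E\to E'$ of finite order.
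\end{proof}

\end{document}
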